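\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{intropic}{Theorem \ref{thm:pic}}
\newtheorem*{introper}{Theorem \ref{thm:periods}}
\newtheorem*{introdual}{Theorem \ref{thm:dual}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
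\newcommand{\bS}{\mathbf{S}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\HZ}{H\underline{\Z}}
\newcommand{\BPG}{BP^{(\!(G)\!)}}
\newcommand{\BPK}{BP^{(\!(K)\!)}}
\newcommand{\MUG}{MU^{(\!(G)\!)}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ev}{\mathrm{ev}}

\title[Picard groups and duality for cyclic $2$-groups]{Picard groups and duality for Morava $E$-theories with actions of cyclic $2$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, at the prime $2$, the Picard group of $E_h^{hC_{2^n}}$ for every height $h$ and every cyclic $2$-subgroup of the Morava stabilizer group $\mathbb{S}_h$. The group is generated by representation spheres and is a sum of $n$ explicit cyclic groups. We give a closed formula that decides which virtual representations are periods of $E_h$, and we identify the Gross--Hopkins dual of $E_h$ equivariantly. For $n=1$ these results are due to Heard, Li, and Shi.
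\end{abstract}
\maketitle

\section{Introduction}

Write $E=E_h$ for the Lubin--Tate spectrum of the height $h$ Honda formal group over $\F=\F_{2^h}$, so that
\[
E_*\cong \W[\![u_1,\ldots,u_{h-1}]\!][u^{\pm1}],\qquad \W=\W(\F).
\]
The stabilizer group $\mathbb{S}_h$ acts on $E$, and it contains a cyclic group $G=C_{2^n}$ exactly when $2^{n-1}$ divides $h$ \cite{Hewett}. This paper concerns the invertible modules over the higher real $K$-theory $E^{hG}$.

For $G=C_2$, Heard, Li, and Shi \cite{HLS} proved that $\Pic(E^{hC_2})\cong\Z/2^{h+2}$. They combined the descent method of Mathew and Stojanoska \cite{MS} with the complete calculation of the homotopy fixed point spectral sequence by Hahn and Shi \cite{HS}. For $G=C_4$ and $h=2$, Beaudry, Bobkova, Hill, and Stojanoska \cite{BBHS} obtained $\Z/32\oplus\Z/2$, again from a complete calculation. To our knowledge no other case with $n\geq2$ has been determined, and in general the homotopy fixed point spectral sequence is unknown. We compute the Picard group without it.

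\begin{intropic}
For every subgroup $G=C_{2^n}\subset\mathbb{S}_h$ with $n\geq1$, the map $RO(G)\to\Pic(E^{hG})$ given by $V\mapsto(\Sigma^VE)^{hG}$ is surjective, and
\[
\Pic(E^{hG})\cong\Z/2^{h+n+1}\oplus\bigoplus_{i=1}^{n-1}\Z/2^{h/2^i}.
\]
The first summand is generated by $\Sigma E^{hG}$.
\end{intropic}

For example, $\Pic(E_4^{hC_8})\cong\Z/256\oplus\Z/4\oplus\Z/2$. Corollary \ref{cor:finite} extends the calculation to the finite subgroups $F$ of the extended stabilizer group $\mathbb{G}_h$ for which $F\cap\mathbb{S}_h$ has a nontrivial cyclic $2$-Sylow subgroup. The only noncyclic possibility is $Q_8$, which occurs for $h\equiv2\pmod 4$ and which we do not treat.

Call $V\in RO(G)$ a \emph{period} of a $G$-ring spectrum $A$ if $\Sigma^VA\simeq A$ as $A$-modules. Building on Hill--Hopkins--Ravenel \cite{HHR} and Meier--Shi--Zeng \cite{MSZ2}, Duan, Hill, Li, Liu, Shi, Wang, and Xu \cite{DHL} showed that $2^{h+n+1}$ is a period of $E$. They also constructed a subgroup of finite index in the lattice of all periods, leaving the full lattice open. Theorem \ref{thm:pic} shows that their integer period is minimal, and the next result determines the lattice. For $1\neq g\in G$, let $\deg(1-g)=2^{2h/\mathrm{ord}(g)}$ be the degree of the isogeny $1-g$.

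\begin{introper}
A virtual representation $V\in RO(G)$ is a period of $E$ if and only if, for every subgroup $K\subseteq G$,
\[
\frac{1}{2|K|}\sum_{1\neq g\in K}\frac{\dim V^{g^2}-2\dim V^g}{\deg(1-g)}\in\Z.
\]
\end{introper}

Heard, Li, and Shi also showed that the Gross--Hopkins dual $IE=F(M_hE,I_{\Q/\Z})$ is $C_2$-equivariantly equivalent to $\Sigma^{h+4}E$. Here is the statement for all $n$, in which $\lambda$ is the rotation of the plane through $2\pi/2^n$.

\begin{introdual}
Let $h=2^{n-1}m$. There is an equivalence of $G$-equivariant $E$-modules
\[
IE\simeq\Sigma^{m\R[G/C_2]+2-\lambda}E.
\]
\end{introdual}

For $n\geq2$ it follows that $IE$ is an integer suspension of $E$ only when $h=2$. The Spanier--Whitehead dual is an integer suspension only when $h\in\{2,4,8\}$, which answers a question of Moreno Del Angel \cite{Moreno} in the negative (Corollary \ref{cor:selfdual}). In Section \ref{sec:exotic} we improve the lower bound of \cite{HLS} for the exotic $K(h)$-local Picard group at every even height.

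\subsection*{Outline of proof}
We descend one step at a time, from the index two subgroup $H$ to $G$. We apply the $G/H$-Tate construction to the $H$-fixed points of the slice tower. The resulting spectral sequence has the same shape for every $n$, and its differentials are the slice differentials of \cite{HHR}. It is a Tate version of the localized slice spectral sequence of \cite{MSZ1,MSZ2}; see also \cite{LSY}. For an invertible module that is trivial on $H$, the identity $d^2=0$ leaves two choices for each differential on a generator. The quadratic equation that appears is the one obtained in \cite{HLS} from the formula of \cite{MS}. This gives the order of the Picard group and shows that representation spheres generate it.

To find the relations, we transport a period of $E$ to the high slices of the finite type spectrum $\BPG\langle m\rangle$. An Euler characteristic count then shows that a certain rational function takes an integer value at $1$, and this yields the formula above. The duality theorem is proved by dualizing the slice tower of $E$. The models for that argument are the first proof in \cite{HLS} and the work of Greenlees and Meier \cite{GM}, both for $C_2$.

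\section{Background}

All spectra are $2$-local and all $G$-spectra are genuine. We fix $G=\langle\gamma\rangle\subset\mathbb{S}_h$ of order $2^n\geq2$ and write $h=2^{n-1}m$, where $m$ may be even. Let $G_j$ be the subgroup of order $2^j$, let $H=G_{n-1}$, and let $Q=G/H$. For $K=G_j\neq e$ put $m_K=m_j=2^{n-j}m$. The sign and regular representations of $K$ are $\sigma_K$ and $\rho_K$, and we omit the subscript when $K=G$.

We regard $E$ as a cofree commutative ring $G$-spectrum. The extension $E^{hF}\to E$ is faithful Galois for every finite $F\subset\mathbb{G}_h$ \cite[Prop.~3.6]{HMS}. Hence $\Pic(E^{hG})$ is the group of invertible $E$-modules in $G$-spectra \cite[Sec.~3]{BBHS}.

\subsection{Slices and the Tate construction}
We use the regular slice filtration \cite{Ullman}, with cofiber sequences $P_tX\to X\to P^{t-1}X$ and slices $P^t_tX$. By \cite{HY}, we have $X\geq t$ if and only if $\Phi^KX$ is $\lceil t/|K|\rceil$-connective for all $K$. The filtration is multiplicative and commutes with restriction, $P_0X$ is the connective cover, and $P_{t+|G|}\Sigma^\rho X\simeq\Sigma^\rho P_tX$. If $X\geq t$, its homotopy groups vanish below degree $\min(t,t/|G|)$. If $X\leq t$, they vanish above degree $\max(t,t/|G|)$.

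For a $G$-spectrum $X$, set
\[
X^\wedge=F(EQ_+,X),\qquad T(X)=\Phi^G(X^\wedge)\simeq(X^H)^{tQ}.
\]
Both functors invert $G$-maps that are $H$-equivalences, and $X^\wedge\simeq X$ if $X$ is cofree. The functor $T$ is lax symmetric monoidal, and $T(\Sigma^VX)\simeq\Sigma^{\dim V^G}T(X)$. Since $(X^\wedge)^G\simeq(X^H)^{hQ}$, the norm sequence gives
\begin{equation}\label{eq:norm}
\pi_i^GX^\wedge\cong\pi_iT(X)\quad\text{for $i<0$, if $X^H$ is connective.}
\end{equation}

\subsection{Pure slices}
A \emph{$t$-cell} is a $G$-spectrum $\widehat S=G_+\wedge_KS^{k\rho_K}$ with $K\neq e$ and $k|K|=t$. For the trivial group the cells are the even spheres. There are no $t$-cells for odd $t$, and a $t$-cell restricts to a finite sum of $t$-cells for each subgroup. The following adapts the notion of a pure and isotropic spectrum from \cite{HHR}.

\begin{defn}
A \emph{pure $t$-slice} is a filtered colimit of finite sums of spectra $\HZ\wedge\widehat S$, where $\widehat S$ is a $t$-cell. A $G$-spectrum is \emph{pure} if all its slices are pure. Let $\cL_t$ be the category of $G$-modules that are filtered colimits of finite sums of the modules $\pi_t^e(\HZ\wedge\widehat S)=\Ind_K^G\sgn_K^{k}$.
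\end{defn}

\begin{lem}\label{lem:pure}
The functor $\pi_t^e$ is an equivalence from the $\infty$-category of pure $t$-slices to $\cL_t$. Its inverse $\bS$ has the following properties.
\begin{enumerate}
\item $\pi_i^G\bS(L)=0$ for $-4<i<0$.
\item If $|G|\nmid t$, then $a_\sigma$ acts by zero on $\pi_\star^G\bS(L)$, and $\Phi^G\bS(L)\simeq T(\bS(L))\simeq0$.
\item If $t=k|G|$, then $\Phi^G\bS(L)\to T(\bS(L))$ is the $k$-connective cover, and
\[
\pi_*T(\bS(L))=\widehat L[b^{\pm1}],\qquad \widehat L=\widehat H^0\bigl(Q;(L\otimes\sgn^k)^H\bigr).
\]
Here $\widehat L$ lies in degree $k$, and $b=u_{2\sigma}/a_\sigma^2$ in degree $2$.
\item If $Y$ is a $G$-spectrum whose restriction to $H$ is a pure $t$-slice, and $L=\pi^e_tY$ lies in $\cL_t$, then there is a $G$-map $Y\to\bS(L)^\wedge$ that is an $H$-equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be a pure $t$-slice with $\pi^e_tY=L$, and let $\widehat S=G_+\wedge_KS^{k\rho_K}$ be a $t$-cell. The $K$-spectrum $\Sigma^{-k\rho_K}Y$ is a filtered colimit of sums of spectra $\HZ\wedge K/K'_+$. It is therefore the Eilenberg--Mac Lane spectrum of the fixed point Mackey functor of $L\otimes\sgn_K^k$. It follows that $\Map^G(\HZ\wedge\widehat S,Y)$ is the discrete set
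\[
(L\otimes\sgn_K^k)^K=\Hom_G(\Ind_K^G\sgn_K^k,L).
\]
Passing to colimits in the source gives full faithfulness, and then essential surjectivity.

For (1)--(3) it suffices to consider $\HZ\wedge\widehat S$, since $T$ commutes with filtered colimits of uniformly bounded above spectra. Part (1) is the Cell Lemma \cite[Lem.~8.2]{HHR}. If $K\neq G$, the cell is induced from $H$, so that $a_\sigma$, $\Phi^G$, and $T$ vanish on it. If $K=G$, use that $\pi_*\Phi^G\HZ\to\pi_*T(\HZ)$ is the inclusion $\F_2[b]\subset\F_2[b^{\pm1}]$. For (4), take the identity in
\[
\Map^G(Y,\bS(L)^\wedge)\simeq\Map^H(Y,\bS(L))^{hQ}\simeq\Hom_G(L,L).\qedhere
\]
\end{proof}

By (1), a pure spectrum satisfies $\pi^G_{k\rho-i}X=0$ for $i=1,2,3$ and all $k$. We need a converse.

\begin{lem}\label{lem:criterion}
Suppose that $\pi^G_{k\rho-1}X=\pi^G_{k\rho-2}X=0$. Suppose also that, for $(k-1)|G|\leq t<k|G|$, the restriction of $P_t^tX$ to $H$ is pure and $\pi_t^eX\in\cL_t$. Then $P^t_tX$ is pure for these $t$.
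\end{lem}

\begin{proof}
We may take $k=0$. We use descending induction on $t$, with the hypothesis that $\pi_i^GP^tX=0$ for $i=-1,-2$. This holds for $t=-1$.

Put $Y=P^t_tX$ and $L=\pi^e_tX$. By Lemma \ref{lem:pure}(2) and (3), the cofiber of $\bS(L)\to\bS(L)^\wedge$ is $\leq t-1$. So the map of Lemma \ref{lem:pure}(4) lifts to $Y\to\bS(L)$. Its fiber $Z$ is trivial on $H$, and satisfies $Z\leq t$ and $\Sigma Z\geq t$. Hence $\pi_*^GZ=\pi_*\Phi^GZ$ is concentrated in degree $-1$ if $t>-|G|$, and in degrees $-1$ and $-2$ if $t=-|G|$.

In these degrees $\pi_i^GZ\cong\pi_i^GY$, because $\pi_i^G\bS(L)=0$ for $i\geq-3$. In the same degrees, both outer terms of the exact sequence
\[
\pi^G_{i+1}P^{t-1}X\longrightarrow\pi_i^GY\longrightarrow\pi_i^GP^tX
\]
vanish. Thus $Z\simeq0$ and $Y$ is pure. Lemma \ref{lem:pure}(1) now gives the hypothesis for $t-1$.
\end{proof}

\subsection{Norms of Real bordism}\label{sec:bordism}
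Let $A_*$ be an evenly graded commutative ring with $G$-action, where $C_2$ acts on $A_{2k}$ by $(-1)^k$. The groups
\[
\widehat A_k=\widehat H^0\bigl(Q;(A_{k|G|}\otimes\sgn^k)^H\bigr)
\]
form a graded $\F_2$-algebra $\widehat A$. The norm
\[
N\colon A_{2k}\to\widehat A_k,\qquad Nx=x\cdot\gamma x\cdots\gamma^{2^{n-1}-1}x,
\]
is a $G$-invariant ring homomorphism, since the cross terms of $N(x+y)$ are transfers from $H$. We write $G\cdot x$ for the list of the $2^{n-1}$ factors of $Nx$. If $A_*$ is a polynomial or Laurent polynomial ring over $\Z_{(2)}$ or $\W$ on lists $G\cdot x_i$, then the monomial basis shows that $\widehat A$ is the corresponding ring over $\F_2$ or $\F$ on the $Nx_i$. A superscript $K$ indicates the same constructions for a subgroup $K\neq e$.

We recall the facts we need about the norms $\BPG$ and $\MUG$. By \cite[Sec.~5]{HHR} and \cite[Sec.~1.3]{BHSZ},
\[
\pi_*^e\BPG=\Z_{(2)}[G\cdot t_1,G\cdot t_2,\ldots],\qquad |t_i|=2(2^i-1).
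\]
This ring carries a $2$-typical formal group law $\cF$ and a strict isomorphism
\[
\psi\colon\cF\to\cF^\gamma,\qquad \psi(x)=x+_{\cF^\gamma}t_1x^2+_{\cF^\gamma}t_2x^4+_{\cF^\gamma}\cdots.
\]
Modulo $2$, the composite of the $2^{n-1}$ successive conjugates of $\psi$ is $[-1]_\cF$. We put $f_i=Nt_i$.

The spectrum $\BPG$ is pure \cite[Thm.~6.1]{HHR}. The spectral sequence of the tower $\{\Phi^GP_{k|G|}\BPG\}_k$ has first page $\F_2[b,f_1,f_2,\ldots]$. We index it so that $d_r$ raises $k$ by $r$. The Slice Differentials Theorem (\cite[Thm.~9.9]{HHR}; see also \cite{MSZ2}) states that
\begin{equation}\label{eq:slicediff}
d_{2^{s+1}-1}(b^{2^s})=f_{s+1}\qquad(s\geq0).
\end{equation}

For $K\neq e$, the restriction of $\MUG$ to $K$ is the norm of a smash power of $MU_\R$. Hence $\pi^e_*\MUG$ is polynomial over $\pi_*^e\BPK$ on lists $K\cdot x_i$. Every class $x\in\pi_{2k}^e\MUG$ has a unique lift $\bar x\in\pi^{C_2}_{k\rho_{C_2}}\MUG$, and the same holds for $E$ by \cite{HS}. The classes $N_{C_2}^K\bar v_i$, for $i\geq1$, have trivial geometric fixed points, because $\Phi^{C_2}BP_\R\simeq H\F_2$.

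Finally, by \cite{HS} there are maps of homotopy ring $G$-spectra $\BPG\to\MUG\to E$, and we fix a choice. The class $N^K_{C_2}\bar u$ shows that $\rho_K$ is a period of $E$ as a $K$-spectrum. Since $N_{C_2}^K\bar v_h$ is a unit in $E$, we have $\Phi^KE\simeq0$ for all $K\neq e$. Every module over a ring with this property is cofree \cite[Sec.~10]{HHR}.

\subsection{The action on the Lubin--Tate ring}
The description of $E_*$ below is due to Hill--Hopkins--Ravenel and Beaudry--Hill--Shi--Zeng \cite{BHSZ}. It is proved there for particular formal groups, so we include an argument that applies to ours. Let $\zeta$ be a primitive $2^n$-th root of unity.

\begin{lem}\label{lem:fgl}
Let $\pi_*^e\BPG\to C$ be a $G$-invariant homomorphism to an $\F_2$-algebra that kills $t_1,\ldots,t_{s-1}$. Then over $C$ we have $[2]_\cF(x)=cx^{2^{2^{n-1}s}}+(\text{higher terms})$, where $c$ is a unit times a positive power of $t_s$.
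\end{lem}

\begin{proof}
Over $C$, the map $\psi$ is an automorphism of $\cF$ with $\psi^{2^{n-1}}=[-1]$. So $\Z[\zeta]$ acts on $\cF$, with $[\zeta-1](x)=t_sx^{2^s}+\cdots$. Now use that $2$ is a unit times $(\zeta-1)^{2^{n-1}}$.
\end{proof}

Let $\m\subset E_0$ be the maximal ideal. Since $\F^\times$ has odd order, $G$ acts trivially on $E_*/\m$. The lemma shows that $t_1,\ldots,t_{m-1}\in\m E_*$ and that $t_m$ is a unit. Define elements of $\m$ by
\[
\tau_0=\gamma u/u-1,\qquad \tau_i=t_iu^{1-2^i}\quad(0<i<m).
\]
Let $\Xi$ be the set of the $h$ symbols $\gamma^j\tau_i$ with $0\leq j<2^{n-1}$ and $0\leq i<m$. As a $G$-set it consists of $m$ copies of $G/C_2$. Put
\[
\cP=\W[\Xi],\qquad \delta=1+\prod_{0\leq j<2^{n-1}}(1+\gamma^j\tau_0)\in\cP^G.
\]

\begin{prop}\label{prop:ring}\leavevmode
\begin{enumerate}
\item There is a $G$-equivariant isomorphism $E_0\cong\W[\![\Xi]\!]/\delta$, and $\Xi$ is a regular system of parameters.
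\item $E_t\in\cL_t$ for all $t$.
\item $\widehat E=\F[\![N\tau_1,\ldots,N\tau_{m-1}]\!][(Nu)^{\pm1}]$, and $N\colon E_*\to\widehat E$ is surjective.
\item There is a $G$-invariant ring homomorphism $\ev\colon E_0\to\W[\zeta]$ with $\ev(\gamma u/u)=\zeta$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\delta=0$ in $E_0$ because $\gamma^{2^{n-1}}u=-u$. In particular $2\in(\Xi)$. Suppose that $(\Xi)\neq\m$. A nonzero representation of a $2$-group over $\F$ has a trivial one-dimensional quotient. So there is a $G$-stable ideal $J\supseteq(\Xi)$ such that $E_0/J\cong\F[y]/y^2$ with trivial action. As $\tau_0\in J$, the action on $E_*/J$ is trivial too. Lemma \ref{lem:fgl} gives $v_1,\ldots,v_{h-1}\in JE_*$, so $J=\m$, a contradiction. Thus $\W[\![\Xi]\!]/\delta\to E_0$ is a surjection of regular local rings of dimension $h$, which proves (1). For (4), send each $\gamma^j\tau_0$ to $\zeta-1$ and the other variables to zero.

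Let $B_*=\W[G\cdot t_1,\ldots,G\cdot t_{m-1},G\cdot u^{\pm1}]$. Then $B_0=\cP/\delta$, and $E_*$ is obtained from $B_*$ by completing at the $G$-stable maximal ideal $(\Xi)$ of $B_0$. The ring $B_0$ is finite over the Noetherian ring $B_0^G$, and $(\Xi)$ is the only prime over its contraction. Therefore $E_0^G$ is the completion of $B_0^G$, it is flat over $B_0^G$, and
\[
E_t\cong B_t\otimes_{B_0^G}E_0^G.
\]
The monomial basis shows that $B_t\in\cL_t$. By Lazard's theorem $E_t$ is a filtered colimit of finite sums of copies of $B_t$, which proves (2). By flatness, $\widehat E$ is the completion of $\widehat B=\F[N\tau_1,\ldots,N\tau_{m-1}][(Nu)^{\pm1}]$. The local homomorphism $N\colon E_0\to\widehat E_0$ is surjective on residue fields and on cotangent spaces, which proves (3).
\end{proof}

\section{Generators for the Picard group of $E^{hG}$}
In this section we compute the kernel of the restriction $\Pic(E^{hG})\to\Pic(E^{hH})$. We will later need the same argument for localizations of $\MUG$, so we isolate its hypotheses.

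\subsection{A Tate spectral sequence}
\begin{defn}\label{def:adm}
Let $A$ be a cofree $E_\infty$-ring in $G$-spectra with a homotopy ring map $\BPG\to A$, and write $A_*=\pi^e_*A$. We call $A$ \emph{admissible} if $A_t\in\cL_t$ for all $t$ and the following hold for every subgroup $K\neq e$.
\begin{enumerate}
\item Every element of $\widehat A^K_k$ is represented by the underlying class of an element of $\pi^K_{k\rho_K}A$.
\item For $0\leq s<m_K$, the ring $\widehat A^K/(f^K_1,\ldots,f^K_s)$ is a domain in which $f_{s+1}^K\neq0$. For $s=m_K$ it is zero.
\end{enumerate}
\end{defn}

\begin{ex}
The spectrum $E$ is admissible, by Proposition \ref{prop:ring} applied to each $K$. For (1), note that every element of $\widehat E^K_k$ has the form $N^Kx$, and so is represented by $N_{C_2}^K\bar x$.
\end{ex}

Let $X$ be a $G$-spectrum that is pure as an $H$-spectrum and has $\pi^e_tX\in\cL_t$ for all $t$. By Lemma \ref{lem:pure}, the tower $\{T(P_{k|G|}X)\}_{k\in\Z}$ gives a spectral sequence with
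\[
\cE_1(X)=\widehat X[b^{\pm1}].
\]
For $x\in\widehat X_k$, the class $xb^i$ has \emph{weight} $k$ and \emph{degree} $k+2i$. The differential $d_r$ raises weight by $r$ and lowers degree by $1$, so it lowers the exponent of $b$ by $(r+1)/2$. The construction takes rings and modules to spectral sequences of rings and modules.

We also use the part of the tower in weights $\geq k$. Its limit is zero, because the connectivity of $(P_tX)^H$ tends to infinity with $t$. In all cases below the differentials have bounded length. The truncated spectral sequence then converges strongly to $\pi_*T(P_{k|G|}X)$ by \cite[Thm.~7.1]{Boardman}. In weights $\geq k$ it has the same infinite cycles as the full spectral sequence.

\begin{prop}\label{prop:ss}
An admissible ring $A$ is pure. For $0\leq s\leq m$ and $2^s\leq r<2^{s+1}$,
\[
\cE_r(A)=\widehat A/(f_1,\ldots,f_s)\,[b^{\pm2^s}].
\]
The differentials are $\widehat A$-linear, and are generated by \eqref{eq:slicediff}. In particular $\cE_{2^m}(A)=0$.
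\end{prop}

\begin{proof}
By induction on the group we may assume that $A$ is pure as an $H$-spectrum, so that the spectral sequence is defined. Condition (1) of Definition \ref{def:adm} shows that $\widehat A$ consists of infinite cycles. Suppose that $\cE_{2^s}$ is as stated, with $s<m$. For $2^s\leq r<2^{s+1}-1$, the number $(r+1)/2$ is not a multiple of $2^s$, so $d_r=0$. The map of towers $\Phi^GP_*\BPG\to T(P_*A)$ gives the differential \eqref{eq:slicediff}. By condition (2), $f_{s+1}$ is a nonzerodivisor on this page, so $\cE_{2^{s+1}}$ is as stated.

We claim that $\pi_{k-1}$ and $\pi_{k-2}$ of $T(P_{k|G|}A)$ vanish. Let $xb^i$ be an infinite cycle in one of these degrees, of weight $k'\geq k$. Then $i<0$ and $k'-k\geq-2i-2$. Since $\cE_{2^m}=0$, it is a boundary in the full spectral sequence. A differential $d_{2^s-1}$ can hit this bidegree only if $2^s$ divides $i$. In that case $k'-k\geq2^{s+1}-2\geq2^s-1$, so the source has weight at least $k$. Hence $xb^i$ is also a boundary in the truncated spectral sequence, which proves the claim.

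Put $Y=\Sigma^{-k\rho}A$ and let $i\in\{-1,-2\}$. The claim and \eqref{eq:norm} give $\pi_i^G(P_0Y)^\wedge=0$. For $t<0$ we have $(P^t_tY)^\wedge\simeq\bS(L)^\wedge$ with $L=\pi_t^eY$. The cofiber of $\bS(L)\to\bS(L)^\wedge$ has homotopy only in degrees $\leq-3$, so $\pi_i^G(P_t^tY)^\wedge=0$ by Lemma \ref{lem:pure}(1). Thus $\pi^G_i(P^{-1}Y)^\wedge=0$. As $Y\simeq Y^\wedge$, we obtain $\pi_i^GY=0$. This holds for all $k$, so $A$ is pure by Lemma \ref{lem:criterion}.
\end{proof}

\subsection{Modules that are trivial on $H$}
\begin{prop}\label{prop:step}
Let $A$ be admissible.
\begin{enumerate}
\item Let $M$ be a cofree $A$-module that is equivalent to $A$ after restriction to $H$. If the $A_0$-module $\pi_0^eM$ has a $G$-invariant generator, then $\Sigma^{j(2\sigma-2)}M\simeq A$ for some $j$.
\item The element $j(2\sigma-2)$ is a period of $A$ if and only if $2^m$ divides $j$.
\end{enumerate}
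\end{prop}

For $A=E$, part (2) also follows from \cite[Thm.~B]{MSZ2} and \cite{HS}.

\begin{proof}
Let $x$ be an invariant generator. Then $\cE_1(M)$ is free over $\cE_1(A)$ on $x$. Suppose that, for some $s<m$, a class $y=xb^j$ survives to $\cE_{2^s}(M)$ and freely generates it over $\cE_{2^s}(A)$. For degree reasons, the first possible differential is
\[
d_{2^{s+1}-1}(y)=cb^{-2^s}y,\qquad c\in\widehat A/(f_1,\ldots,f_s).
\]
Applying the differential again gives
\[
0=c(f_{s+1}+c)\,b^{-2^{s+1}}y.
\]
The coefficient ring is a domain, so $c=0$ or $c=f_{s+1}$. Thus $y$ or $b^{2^s}y$ is a cycle, and this cycle freely generates the next page. The page $\cE_{2^m}(M)$ is therefore zero, and some $xb^j$ is an infinite cycle. It lifts to $\pi_{2j}T(P_0M)$.

Put $\alpha=j(2\sigma-2)$. The class $xu_{2\sigma}^j\in\pi_0^G(\Sigma^\alpha P^0_0M)^\wedge$ maps to $xb^j$ in $\pi_0T(\Sigma^\alpha P_0^0M)$. Since $\alpha$ restricts to zero on $H$, \eqref{eq:norm} gives
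\[
\pi_{-1}^G(\Sigma^\alpha P_1M)^\wedge\cong\pi_{2j-1}T(P_1M).
\]
The boundary of $xb^j$ is zero, and hence so is the boundary of $xu_{2\sigma}^j$. So this class lifts to $(\Sigma^\alpha P_0M)^\wedge$. Its image in $(\Sigma^\alpha M)^\wedge\simeq\Sigma^\alpha M$ defines a module map $A\to\Sigma^\alpha M$. This is an underlying equivalence of cofree spectra, which proves (1).

If $2^m\mid j$, then $b^j$ is an infinite cycle, and the preceding paragraph shows that $\alpha$ is a period. Conversely, a module generator in $\pi_0^G\Sigma^\alpha A$ lifts to $(\Sigma^\alpha P_0A)^\wedge$, because $\pi_0^G(\Sigma^\alpha P^{-1}A)^\wedge=0$. It gives an infinite cycle $cb^j$ with $c\in\widehat A_0^\times$. By Proposition \ref{prop:ss}, this forces $2^m\mid j$.
\end{proof}

It remains to decide when an invariant generator exists. We filter the units, in the manner of Fossum and Griffith \cite{FG}. The same quadratic equation appears, with $N\tau_0$ in place of $f_{s+1}$.

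\begin{lem}\label{lem:h1}
The group $H^1(Q;(E_0^H)^\times)$ has order $2$ and is generated by $-1$.
\end{lem}

\begin{proof}
Put $\cO=E_0^H$. The cocycles are the units $c$ with $c\cdot\gamma c=1$, and the coboundaries are the units $\gamma y/y$. Applying $\ev$ shows that $-1$ is not a coboundary. If $n=1$, the only cocycles are $\pm1$. Assume that $n\geq2$, and put $\nu=2^{n-1}$.

Filter $\cO$ by $\cO_i=\cO\cap\m^i$. We have $\gr E_0=\F[\Xi]$, and orbit sums of monomials lift to invariants, so $\gr\cO=\F[\Xi]^H$. The group $Q$ permutes the $H$-orbit sums, and fixes only the $G$-invariant monomials. Thus both $\widehat H^0(Q;\gr\cO)$ and $\widehat H^1(Q;\gr\cO)$ are identified with
\[
\F[N\tau_0,\ldots,N\tau_{m-1}],
\]
where $N\tau_i$ now denotes the product of the conjugates in $E_0$, of filtration $\nu$. Expand the relation $\delta=0$ and collect the non-invariant monomials into orbits. This gives $\theta\in1+\cO_1$ with $\theta+\gamma\theta=-N\tau_0$.

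Let $Z_i$ be the group of cocycles in $1+\cO_i$. Every cocycle lies in $Z_1$. Taking leading terms gives a homomorphism $Z_i\to\widehat H^1(Q;\gr_i\cO)$. An element of its kernel can be moved into $Z_{i+1}$ by the coboundary of an element of $1+\cO_i$. Since $\cO$ is complete, it suffices to show that the image is zero for $i\neq\nu$, and has at most two elements for $i=\nu$.

We may assume that $\nu\mid i$. Take an element of the image and lift it to a $G$-invariant $\mu\in\cO_i$. Up to a coboundary, the cocycle is $(1+\theta\mu)c'$ with $c'\in1+\cO_{i+1}$. Then
\[
(c'\cdot\gamma c')^{-1}=1-N\tau_0\cdot\mu+\theta\cdot\gamma\theta\cdot\mu^2\in1+\cO_{i+\nu}.
\]
The group $\widehat H^1(Q;\gr_j\cO)$ vanishes for $i<j<i+\nu$, so we can move $c'$ into $1+\cO_{i+\nu}$ by coboundaries. The term of $c'\cdot\gamma c'$ in $\gr_{i+\nu}\cO$ is then a transfer. In $\widehat H^0(Q;\gr\cO)$ we obtain $N\tau_0\cdot\mu=0$ if $i>\nu$, and $\mu(N\tau_0+\mu)=0$ if $i=\nu$. This ring is a domain, so the result follows.
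\end{proof}

\begin{thm}\label{thm:exact}
There is a short exact sequence
\[
0\longrightarrow\Z/2^{m+1}\longrightarrow\Pic(E^{hG})\longrightarrow\Pic(E^{hH})\longrightarrow0
\]
whose kernel is generated by $\Sigma^{1-\sigma}E$. The map $RO(G)\to\Pic(E^{hG})$ is surjective, and
\[
|\Pic(E^{hG})|=2^{\,n+1+m_1+\cdots+m_n}.
\]
\end{thm}

\begin{proof}
Let $M$ be an invertible module that is trivial on $H$. Then $(\pi_0^eM)^H$ is free of rank one over $E_0^H$, and its $Q$-action defines a class in $H^1(Q;(E_0^H)^\times)$. This class vanishes exactly when there is an invariant generator, and suspension by $1-\sigma$ multiplies it by $-1$. Lemma \ref{lem:h1} and Proposition \ref{prop:step} now identify the kernel.

By induction, $RO(H)$ surjects onto $\Pic(E^{hH})$. The base case is $\Pic(E)=\Z/2$, generated by $\Sigma E$ \cite{BR}. If $H\neq e$, then $RO(H)$ is generated by the period $\rho_H$ and by restrictions of representations of $G$. Hence $RO(G)$ surjects onto $\Pic(E^{hH})$, and the remaining claims follow.
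\end{proof}

\section{The periods of $E$ and the structure of the Picard group}
We now solve the extension problems in Theorem \ref{thm:exact}. For $V\in RO(G)$ and $1\leq i,j\leq n$, define
\[
e_j(V)=\dim V^{G_{j-1}}-2\dim V^{G_j},\qquad
\eta_i(V)=\sum_{j=1}^i2^{\,j-i-2-m_j}e_j(V).
\]
There are $2^{j-1}$ elements of order $2^j$, so $\eta_i(V)$ is the expression in the introduction for $K=G_i$.

\subsection{Passage to a spectrum of finite type}
Let $R=\BPG\langle m\rangle$. This is an $\MUG$-module with $\pi_*^eR=\Z_{(2)}[G\cdot t_1,\ldots,G\cdot t_m]$. Its slices are $P_t^tR\simeq\HZ\wedge\widehat S_t$, where $\widehat S_t$ is the finite sum of $t$-cells in the twisted monoid ring $S^0[G\cdot\bar t_1,\ldots,G\cdot\bar t_m]$; see \cite{HHR} and \cite[Thm.~2.5]{BHLSZ}. We do not need a ring structure on $R$.

For a subgroup $K\neq e$ and $1\leq i\leq h$, let $w_i=N_{C_2}^K\bar v_i$. We grade the polynomial ring $\cS_K=\Z_{(2)}[w_1,\ldots,w_h]$ by multiples of $\rho_K$, so that $w_i$ has the odd degree $2^i-1$. Put
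\[
z_h=w_h,\qquad z_i=w_i^{2^h-1}+w_h^{2^i-1}\quad(1\leq i<h).
\]
The ideal $(z_1,\ldots,z_h)$ has radical $(w_1,\ldots,w_h)$, and every $z_i$ maps to a unit of $E$.

\begin{lem}\label{lem:spread}
Let $V\in RO(K)$ be orientable and of dimension zero. If $V$ is a period of the $K$-spectrum $E$, then it is a period of $A=\MUG[z_i^{-1}]$ for each $i$.
\end{lem}

\begin{proof}
We first check that the $K$-spectrum $A$ is admissible. Let $e\neq K'\subseteq K$. The restriction of $z_i$ to $K'$ lies in the ideal generated by the $N_{C_2}^{K'}\bar v_j$ with $1\leq j\leq h$. Hence $\Phi^{K'}A\simeq0$, and $A$ is cofree. The description of $\pi^e_*\MUG$ in Section \ref{sec:bordism} gives $A_t\in\cL_t$ and condition (1) of Definition \ref{def:adm}.

It also shows that $\widehat A^{K'}/(f_1^{K'},\ldots,f_s^{K'})$ is a localization of a polynomial ring over $\F_2$. For $s<m_{K'}$, the element $f^{K'}_{s+1}$ is nonzero there, since it is nonzero in the corresponding ring for $E$. For $s=m_{K'}$, apply Lemma \ref{lem:fgl} to the norm homomorphism into this quotient. It shows that $N^{K'}v_1,\ldots,N^{K'}v_h$ vanish in the quotient. So does the unit $z_i$, and the quotient is zero.

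Every period of $A$ is a period of $E$, because $z_i$ maps to a unit. We now induct on the subgroup $K'$. If $V$ is a period of $A$ for the index two subgroup of $K'$, then Proposition \ref{prop:step}(1) shows that some $V+j(2\sigma_{K'}-2)$ is a period of $A$ for $K'$. Then $j(2\sigma_{K'}-2)$ is a period of $E$. By Proposition \ref{prop:step}(2) it is a period of $A$, and hence so is $V$.
\end{proof}

\begin{lem}\label{lem:fg}
Fix $K\neq e$ and $s\in\Z$. Let $\Theta$ be an additive functor from pure $s$-slices for $K$ to $\Z_{(2)}$-modules, such that $\Theta(\HZ\wedge\widehat S)$ is finitely generated for every $s$-cell $\widehat S$. Then
\[
\bigoplus_k\Theta\bigl(\Sigma^{-k\rho_K}P^{s+k|K|}_{s+k|K|}R\bigr)
\]
is a finitely generated graded $\cS_K$-module.
\end{lem}

\begin{proof}
Carrick and Hill proved that $\pi_*^eR/(2,v_1,\ldots,v_h)$ is finite \cite[Cor.~3.2]{CH}. Since $\gamma v_i\equiv v_i$ modulo $(2,v_1,\ldots,v_{i-1})$, the ideal $(2,w_1,\ldots,w_h)$ of $\pi_*^eR$ has the same radical as $(2,v_1,\ldots,v_h)$. So $\pi^e_*R$ is finitely generated over $\cS_K$, and therefore so is $L=\bigoplus_k\pi^e_{s+k|K|}R\otimes\sgn_K^k$. By Lemma \ref{lem:pure}, the module in the statement is a quotient of
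\[
\bigoplus_{\widehat S}\Hom_K\bigl(\pi_s^e(\HZ\wedge\widehat S),L\bigr)\otimes\Theta(\HZ\wedge\widehat S),
\]
where $\widehat S$ runs over the finitely many $s$-cells. This is finitely generated because $\cS_K$ is Noetherian.
\end{proof}

\begin{prop}\label{prop:highslices}
If $V\in RO(G)$ is an orientable period of $E$ of dimension zero, then $P^t_t\Sigma^VR$ is pure for all sufficiently large $t$.
\end{prop}

\begin{proof}
Let $K\neq e$ and $a\in\{1,2\}$, and consider $\bigoplus_k\pi^K_{k\rho_K-a}\Sigma^VR$. Only the slices of $\Sigma^{-k\rho_K}R$ in a finite range independent of $k$ contribute. So this $\cS_K$-module is finitely generated by Lemma \ref{lem:fg}. By Lemma \ref{lem:spread}, its localization at $z_i$ is isomorphic to the localization of $\bigoplus_k\pi^K_{k\rho_K-a}R$, which is zero since $R$ is pure. Thus it vanishes for large $k$. As $\pi_t^e\Sigma^VR\cong\pi_t^eR$ lies in $\cL_t$, the result follows from Lemma \ref{lem:criterion} by induction on $K$.
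\end{proof}

\subsection{An Euler characteristic}
Euler characteristics of the following kind are used for a different purpose in \cite{CH}, following Levy. Let $Y$ be a $G_j$-spectrum with finitely many nonzero homotopy Mackey functors, all finite. Put
\[
\chi_j(Y)=\sum_a(-1)^a\log_2|\pi_a^{G_j}Y|,\qquad \varphi_j=2\chi_j-\chi_{j-1}\quad(j\geq1).
\]
If $Z$ is a finite $G_j$-spectrum and $\chi$ is the ordinary Euler characteristic, then
\begin{equation}\label{eq:marks}
\varphi_j(Z\wedge Y)=\chi(\Phi^{G_j}Z)\,\varphi_j(Y).
\end{equation}
Indeed, both sides are additive in $Z$ and agree on orbits. If $Y$ is a $G$-spectrum with contractible underlying spectrum, then
\begin{equation}\label{eq:telescope}
\chi_n(Y)=\sum_{j=1}^n2^{\,j-n-1}\varphi_j(Y).
\end{equation}

Let $W$ be a complex representation of $G$, and put $V=W-\dim_\R W$. Write $\HZ/u_W$ for the cofiber of the orientation class $u_W\colon\HZ\to\Sigma^V\HZ$. Since $\dim V^K\leq0$ for all $K$, the functor $\Sigma^{-V}$ preserves the condition $\geq t$. Hence $\Sigma^V$ preserves the condition $\leq t-1$.

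\begin{lem}\label{lem:uW}
The spectrum $\HZ/u_W$ is $\leq-1$. It has finitely many nonzero homotopy Mackey functors, all finite, and
\[
\varphi_j(\HZ/u_W)=\tfrac12\bigl(e_1(V)+\cdots+e_j(V)\bigr).
\]
\end{lem}

\begin{proof}
Orientation classes multiply, so $\HZ/u_{W\oplus W'}$ is an extension of $\Sigma^V\HZ/u_{W'}$ by $\HZ/u_W$. By \eqref{eq:marks} we may assume that $W$ is a character, say with kernel $G_a$. For $j\leq a$ everything vanishes. For $j>a$, the reduced $G_j$-equivariant cellular chain complex of $S^W$ is
\[
\Z\xleftarrow{\ 2^{j-a}\ }\Z\xleftarrow{\ 0\ }\Z.
\]
So $\pi_*^{G_j}\HZ/u_W$ is $\Z/2^{j-a}$ in degree $-2$, and $\varphi_j=j-a+1$. On the other hand, $e_i(V)$ equals $0$ for $i\leq a$, equals $4$ for $i=a+1$, and equals $2$ for $i>a+1$.
\end{proof}

\begin{prop}\label{prop:euler}
If $V=W-\dim_\R W$ is a period of $E$, then
\[
\sum_{j=1}^n2^{\,j-n-2-m_j}\bigl(e_1(V)+\cdots+e_j(V)\bigr)\in\Z.
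\]
\end{prop}

\begin{proof}
Put $D_t=\HZ/u_W\wedge\widehat S_t$ and $\ell(q)=\sum_{t\geq0}\chi_n(D_t)q^t$. We evaluate $\ell(1)$ in two ways.

\smallskip\noindent(1) The cells of $\bigvee_t\Phi^{G_j}\widehat S_t$ correspond to the monomials in the $2^{n-j}$ conjugates of each $N_{C_2}^{G_j}\bar t_i$, for $1\leq i\leq m$. Such a variable contributes $(2^i-1)2^j$ to $t$, and the odd number $2^i-1$ to the dimension of the cell. By \eqref{eq:marks} and \eqref{eq:telescope},
\[
\ell(q)=\sum_{j=1}^n2^{\,j-n-1}\varphi_j(\HZ/u_W)\prod_{i=1}^m\bigl(1+q^{(2^i-1)2^j}\bigr)^{-2^{n-j}}.
\]
So $\ell$ is a rational function, and by Lemma \ref{lem:uW} the number in the statement is $\ell(1)$.

\smallskip\noindent(2) Put $C_t=P^{t-1}\Sigma^VP_tR$. Since $\Sigma^VP^{t-1}R\leq t-1$, there are cofiber sequences
\[
P_t\Sigma^VR\longrightarrow\Sigma^VP_tR\longrightarrow C_t,
\]
compatible as $t$ varies. Hence the cofiber of $C_{t+1}\to C_t$ is the cofiber of a map $P^t_t\Sigma^VR\to\Sigma^VP^t_tR$, which is an underlying equivalence. By Lemma \ref{lem:uW} we have $D_t\leq t-1$. So $D_t\simeq P^{t-1}\Sigma^VP^t_tR$, and the map factors as
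\[
P^t_t\Sigma^VR\longrightarrow P_t^tR\xrightarrow{\ u_W\ }\Sigma^VP_t^tR.
\]
By Proposition \ref{prop:highslices} and Lemma \ref{lem:pure}, the first arrow is an equivalence for all $t$ at least some $t_0\geq1$. For these $t$ we obtain cofiber sequences
\begin{equation}\label{eq:layers}
C_{t+1}\longrightarrow C_t\longrightarrow D_t.
\end{equation}
Each $C_t$ is bounded above and below, and its connectivity tends to infinity with $t$. So for $t\geq t_0$ its homotopy groups are finite, and its underlying spectrum is contractible. Put $c(q)=\sum_{t\geq t_0}\chi_n(C_t)q^t$. Then \eqref{eq:layers} gives
\begin{equation}\label{eq:ell}
\ell(q)=p(q)+(1-q^{-1})c(q),\qquad p\in\Z[q].
\end{equation}

\smallskip\noindent(3) We claim that $c$ is a rational function with no pole at $q=1$. Fix $K=G_j\neq e$ and $t\geq t_0$. For $k\geq0$ consider the $K$-spectra
\[
Y_k=\Sigma^{-k\rho_K}C_{t+k|K|}\simeq P^{t-1}\Sigma^VP_t\Sigma^{-k\rho_K}R.
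\]
Their homotopy groups lie in a range of degrees independent of $k$. In this range, only the layers $\Sigma^{-k\rho_K}D_{s+k|K|}$ of \eqref{eq:layers} with $s$ in a fixed finite interval contribute. These constructions are natural for multiplication by the $w_i$. Apply Lemma \ref{lem:fg} with $\Theta=\pi_a^{K'}P^{s-1}\Sigma^V$. It shows that $\bigoplus_{k\geq0}\pi_a^{K'}Y_k$ is a finitely generated $\cS_K$-module for all $a$ and all $K'\subseteq K$.

This module is finite in each degree, and so is killed by a power of $2$. By the Hilbert--Serre theorem,
\[
\sum_{k\geq0}\varphi_j(Y_k)x^k\in\frac{1}{\prod_{i=1}^h(1-x^{2^i-1})}\,\Z[x].
\]
All the exponents $2^i-1$ are odd, so there is no pole at $x=-1$. By \eqref{eq:marks}, we have $\varphi_j(C_{t+k|K|})=(-1)^k\varphi_j(Y_k)$. Substitute $x=-q^{|K|}$, multiply by $q^t$, and sum over $t_0\leq t<t_0+|K|$. We find that $\sum_{t\geq t_0}\varphi_j(C_t)q^t$ is rational with no pole at $q=1$. The claim follows from \eqref{eq:telescope}.

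Now \eqref{eq:ell} gives $\ell(1)=p(1)\in\Z$.
\end{proof}

\subsection{The calculation of the Picard group}
\begin{thm}\label{thm:periods}
A virtual representation $V\in RO(G)$ is a period of $E$ if and only if $\eta_i(V)\in\Z$ for $1\leq i\leq n$.
\end{thm}

\begin{proof}
Let $V$ be a period. Its dimension is even, say $2a$, and $\pi_0^e\Sigma^VE=E_{-2a}\otimes\det V$ has an invariant generator. Applying $\ev$ gives $\zeta^a=\det(\gamma|V)=\pm1$, so $2^n$ divides $2a$. Since $\rho$ is a period with $e_j(\rho)=0$ for all $j$, we may assume that $a=0$. Then $V$ is orientable, and so it is an integer combination of elements $W-2$ with $W$ a complex character. The Picard group is finite, so some positive multiple of each $W-2$ is a period on which all the $\eta_i$ are integral. Adding such multiples, we may assume that $V=W-\dim_\R W$ for a complex representation $W$.

Put $s_j=e_1(V)+\cdots+e_j(V)$. Proposition \ref{prop:euler}, applied to each $G_i$, shows that
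\[
\eta_i'=\sum_{j=1}^i2^{\,j-i-2-m_j}s_j
\]
is an integer. With $\eta_0'=0$ we have $2\eta'_i-\eta'_{i-1}=2^{-1-m_i}s_i$, so $2^{m_i+1}$ divides $s_i$. Now
\[
\eta_i'-\eta_i(V)=\sum_{j=2}^i2^{\,j-i-2-m_j}s_{j-1}.
\]
As $m_{j-1}=2m_j$, the $j$-th term has $2$-adic valuation at least $m_j-(i-j+1)$. This is nonnegative because $m_j\geq2^{n-j}$. Hence $\eta_i(V)\in\Z$.

Conversely, suppose that all the $\eta_i(V)$ are integers. By induction, the restriction of $V$ to $H$ is a period. For $n=1$ this holds because $\dim V\equiv e_1(V)\equiv0\pmod2$. By Theorem \ref{thm:exact}, some $V-j(1-\sigma)$ is a period. The first part shows that $\eta_n(j(1-\sigma))=-j/2^{m+1}$ is an integer. So $j(1-\sigma)$ is a period, and therefore so is $V$.
\end{proof}

\begin{thm}\label{thm:pic}
The map $RO(G)\to\Pic(E^{hG})$ is surjective, and
\[
\Pic(E^{hG})\cong\Z/2^{h+n+1}\oplus\bigoplus_{i=1}^{n-1}\Z/2^{h/2^i},
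\]
with the first summand generated by $\Sigma E^{hG}$.
\end{thm}

\begin{proof}
Surjectivity was shown in Theorem \ref{thm:exact}. Let $\epsilon_1,\ldots,\epsilon_n$ be the standard basis of $\Z^n$, and put $\iota=\epsilon_1+\cdots+\epsilon_n$. The map $e=(e_1,\ldots,e_n)$ sends $1$ to $-\iota$ and $\sigma$ to $2\epsilon_n-\iota$. It sends a complex character with kernel $G_a\neq G$ to $2\epsilon_{a+1}-2(\epsilon_1+\cdots+\epsilon_a)$. So its image is $\Lambda=\Z\iota+2\Z^n$, which has basis $\iota,2\epsilon_2,\ldots,2\epsilon_n$. By Theorem \ref{thm:periods}, the Picard group is the quotient of $\Lambda$ by the subgroup on which all the $\eta_i$ are integral.

The denominator of $\eta_i(\iota)$ is exactly $2^{h+i+1}$, so $\iota$ has order $2^{h+n+1}$. For $2\leq j\leq n$, put
\[
\beta_j=2^{m_j+2}\epsilon_{j-1}-2\epsilon_j.
\]
Then $\eta_i(2^{m_j}\beta_j)$ is $1$ for $i=j-1$ and $0$ otherwise. So the order of $\beta_j$ divides $2^{m_j}$. Since $\beta_j\equiv2\epsilon_j$ modulo $2\Lambda$, the elements $\iota,\beta_2,\ldots,\beta_n$ generate the finite $2$-group $\Pic(E^{hG})$. We obtain a surjection
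\[
\Z/2^{h+n+1}\oplus\bigoplus_{j=2}^n\Z/2^{m_j}\longrightarrow\Pic(E^{hG}).
\]
The two groups have the same order by Theorem \ref{thm:exact}.
\end{proof}

\begin{ex}
For $h=2$ and $G=C_4$ we have $\eta_1=e_1/16$ and $\eta_2=e_1/32+e_2/8$. The element $7+\sigma$ has $(\eta_1,\eta_2)=(-\frac12,-1)$, while $16$ has $(\eta_1,\eta_2)=(-1,-\frac52)$. So $\Sigma^{7+\sigma}E$ generates a summand $\Z/2$ complementary to the suspensions, as found in \cite{BBHS}.
\end{ex}

The passage to larger finite groups follows the reductions in \cite[Sec.~3]{HMS}.

\begin{cor}\label{cor:finite}
Let $F\subset\mathbb{G}_h$ be finite. Suppose that $G=C_{2^n}$ is a $2$-Sylow subgroup of $F_0=F\cap\mathbb{S}_h$, of index $d$. Then $\Pic(E^{hF})\cong\Pic(E^{hG})\oplus\Z/d$.
\end{cor}

\begin{proof}
The kernel of $\mathbb{S}_h\to\F^\times$ is a pro-$2$-group, and $\mathrm{Aut}(G)$ is a $2$-group. So $F_0=G\times C$, where $C\subset\F^\times$ has order $d$. By purity, $\pi_0E^{hG}=E_0^G$, whose unit group is the product of $\F^\times$ and a pro-$2$-group. The descent spectral sequence of \cite{MS} for $C$ therefore identifies the kernel of $\Pic(E^{hF_0})\to\Pic(E^{hG})$ with $H^1(C;\F^\times)\cong\Z/d$. The kernel is generated by a suspension, since $C$ acts faithfully on $E_2/\m$. The map is onto because representations of $G$ extend to $F_0$. This proves the claim for $F_0$.

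The group $F/F_0$ acts faithfully on $\F$. By Galois descent, its higher cohomology vanishes on every semilinear $\W$-module. It also vanishes on $\F^\times$, and hence on the complete filtered group $(E_0^{F_0})^\times$. So $\Pic(E^{hF})\cong\Pic(E^{hF_0})^{F/F_0}$. The action on this group is trivial, because it fixes suspensions and automorphisms of $G$ preserve the functions $e_j$.
\end{proof}

\section{The Gross--Hopkins dual of $E^{hG}$}
Let $J\subset\cP^G$ be the ideal generated by the $h$ elementary symmetric polynomials in $\Xi$. Their images lie in $\pi_0^GE=E_0^G$ and generate an $\m$-primary ideal of $E_0$. Let $\Gamma$ be the stable Koszul complex on these elements, as a functor on modules over $P_0E$ or over $H\underline\cP$. Underlining denotes the fixed point Mackey functor. The underlying spectrum of $\Gamma E$ is $M_hE$ with its natural action.

Let $I_{\Q/\Z}$ denote equivariant Brown--Comenetz duality, so that $\pi^K_\star I_{\Q/\Z}Y$ is the Pontryagin dual of $\pi^K_{-\star}Y$. The $E$-module $I_{\Q/\Z}\Gamma E$ is cofree, and so it is $IE$. We have $\R[\Xi]=m\R[G/C_2]$, and we put
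\[
\bI(Y)=\Sigma^{-\R[\Xi]-2+\lambda}I_{\Q/\Z}\Gamma Y.
\]
We begin with the zero slice $P_0^0E=H\underline{E_0}$.

\begin{lem}\label{lem:dualzero}
There is an equivalence $\bI(H\underline{E_0})\simeq H\underline{E_0}$ that is $E_0$-linear on $\pi_0^e$.
\end{lem}

\begin{proof}
We have $H\underline\cP\simeq H\underline\W\wedge\bigwedge_{x\in\Xi}S^0[x]$, where the smash product is indexed by the $G$-set $\Xi$. Consider the module map
\[
Y=H\underline\W\wedge\bigwedge_{x\in\Xi}\mathrm{fib}\bigl(S^0[x]\to S^0[x^{\pm1}]\bigr)\longrightarrow H\underline\cP.
\]
Here $Y\simeq\Sigma^{-\R[\Xi]}H\underline\Omega$, where $\Omega$ is the $\cP$-module with $\W$-basis the monomials in which every exponent is negative. This module is $J$-power torsion, so $\Gamma Y\simeq Y$.

On $\Phi^K$, the map is the stable Koszul complex on the elements $y_o=\prod_{x\in o}x\in\cP^K$, where $o$ runs over the $K$-orbits of $\Xi$. Its cofiber is built from modules on which some $y_o$ is invertible. Each $y_o$ has positive degree and is integral over the symmetric polynomials, so it has a power in $J\cP^K$. Thus $\Gamma$ kills the cofiber, and $\Gamma H\underline\cP\simeq Y$.

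The element $\delta$ acts injectively on $\cP$. It also acts injectively on $\Omega$, where it is $2$ plus a locally nilpotent operator. Both are permutation modules over $\W$, so $H^1(K;-)$ vanishes on them. Moreover $E_0^K$ is the $J$-adic completion of $(\cP/\delta)^K$. Therefore
\[
\Gamma H\underline{E_0}\simeq\Gamma H\underline{\cP/\delta}\simeq\Sigma^{-\R[\Xi]}H\underline{\Omega/\delta}.
\]
The Pontryagin dual of the torsion $\W$-module $\Omega/\delta$ is
\[
\Ext^1_\W(\Omega/\delta,\W)\cong\Hom_\W(\Omega,\W)/\delta\cong\W[\![\Xi]\!]/\delta\cong E_0.
\]
These isomorphisms are equivariant and $\cP$-linear, and hence $E_0$-linear. So $I_{\Q/\Z}H\underline{\Omega/\delta}$ is the Eilenberg--Mac Lane spectrum of the coinvariant Mackey functor $K\mapsto(E_0)_K$.

For $L\in\cL_0$, the spectrum $\Sigma^{2-\lambda}H\underline L$ is the Eilenberg--Mac Lane spectrum of $K\mapsto L_K$. For $L=\Z_{(2)}$ this holds because $S^\lambda\to S^\lambda/K$ is a map of $2$-spheres of degree $|K|$. The general case follows by inducing and taking filtered colimits. Taking $L=E_0$ completes the proof.
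\end{proof}

\begin{thm}\label{thm:dual}
There is an equivalence $IE\simeq\Sigma^{m\R[G/C_2]+2-\lambda}E$ of $G$-equivariant $E$-modules.
\end{thm}

\begin{proof}
By Lemma \ref{lem:dualzero} and periodicity, the underlying homotopy of $\bI(P^t_tE)$ is concentrated in degree $-t$. We claim that $\bI(P_t^tE)$ is connective for $t<0$, and we check this on $\Phi^K$ for $K\neq e$.

If $t=k|K|$, then $\rho_K$-periodicity gives $\bI(P^t_tE)\simeq\Sigma^{-k\rho_K}H\underline{E_0}$ as $K$-spectra, and this is connective. If $|K|\nmid t$, then $a_{\sigma_K}$ acts by zero on $\pi^K_\star P^t_tE$ by Lemma \ref{lem:pure}(2). The spectrum $\Gamma P_t^tE$ is built from finitely many localizations of $P^t_tE$. So a fixed power of $a_{\sigma_K}$ kills $\pi^K_\star\Gamma P^t_tE$ and its Pontryagin dual. Hence $\Phi^K\bI(P^t_tE)\simeq0$, which proves the claim.

The connectivity of $\bI(P^tE)$ tends to infinity as $t\to-\infty$, so $\bI(P^{-1}E)$ is connective. In the cofiber sequence
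\[
\bI(P^{-1}E)\longrightarrow\bI(P^0E)\longrightarrow\bI(P^0_0E)\simeq H\underline{E_0},
\]
the class $1\in E_0^G$ therefore lifts to $\pi_0^G\bI(P^0E)$. Its image in $\pi_0^G\bI(E)$ restricts to a free generator of $\pi^e_*\bI(E)$. The resulting module map $E\to\bI(E)$ is an underlying equivalence of cofree spectra.
\end{proof}

For $n=1$ the shift is $h+2-2\sigma=h+4-2\rho$, in agreement with \cite{HLS}.

\begin{rem}\label{rem:modules}
If an invertible $E$-module $M$ is equivalent to $E$ as a $G$-spectrum, then it is equivalent to $E$ as a module. Indeed, $E^0E$ is the completed twisted group ring $E_0[\![\mathbb{G}_h]\!]$, so every self-map of $E$ preserves $\m$. An equivalence $E\to M$ therefore sends $1$ to a generator.
\end{rem}

The $K(h)$-local Spanier--Whitehead dual is known. By Beaudry--Goerss--Hopkins--Stojanoska \cite{BGHS} and Clausen \cite{Clausen}, in the form given in \cite[Thm.~A]{Moreno}, there is a $G$-equivalence
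\begin{equation}\label{eq:SW}
DE\simeq\Sigma^{-mh\R[G/C_2]}E.
\end{equation}
Moreno Del Angel asks whether this is always an integer suspension of $E$ \cite[Question~A]{Moreno}. He verifies this for $C_4$ at heights $2$, $4$, and $8$, and for $C_8$ at height $4$.

\begin{cor}\label{cor:selfdual}
Let $n\geq2$.
\begin{enumerate}
\item The $G$-spectrum $IE$ is an integer suspension of $E$ if and only if $h=2$. In that case it is $\Sigma^{22}E$.
\item The $G$-spectrum $DE$ is an integer suspension of $E$ if and only if $h$ is $2$, $4$, or $8$. In these cases it is $\Sigma^{12}E$, $\Sigma^{112}E$, and $\Sigma^{1984}E$, respectively.
\end{enumerate}
\end{cor}

\begin{proof}
Integrality of $\eta_1$ and $\eta_2$ implies that $2^{h/2+1}$ divides $e_1-e_2$. This difference is unchanged by adding an integer to $V$. The representations in Theorem \ref{thm:dual} and \eqref{eq:SW} have
\[
e=(-h-4,-2,\ldots,-2)\qquad\text{and}\qquad e=(h^2,0,\ldots,0).
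\]
For even $h$, the number $2^{h/2+1}$ divides $h+2$ only if $h=2$. It divides $h^2$ only if $h\in\{2,4,8\}$. With Remark \ref{rem:modules}, this proves necessity. Subtracting the stated integers gives, for the largest possible $n$, the vectors
\[
(16,20),\quad(16,12),\quad(128,112,112),\quad(2048,1984,1984,1984).
\]
All the $\eta_i$ are integral on these, so Theorem \ref{thm:periods} applies.
\end{proof}

\section{The exotic $K(h)$-local Picard group}\label{sec:exotic}
Let $\kappa_h$ be the group of invertible $K(h)$-local spectra with trivial Morava module, and let $\nu_2$ be the $2$-adic valuation. In this section smash products are $K(h)$-local. By the theorem of Gross and Hopkins \cite{Strickland}, the dualizing spectrum is
\[
I\simeq\Sigma^{h^2-h}S\langle\det\rangle\wedge\mathsf P\qquad\text{for some }\mathsf P\in\kappa_h.
\]
For even $h$, Heard, Li, and Shi used $C_2$ to show that $\mathsf P$ has order at least $2^{h+1-\nu_2(h+2)}$. Their argument, applied to the largest cyclic $2$-subgroup, now gains a factor of $2^{\nu_2(h)}$.

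\begin{thm}
For even $h$, the element $\mathsf P\in\kappa_h$ has order at least $2^{h+1+\nu_2(h)-\nu_2(h+2)}$.
\end{thm}

\begin{proof}
Take $n=\nu_2(h)+1\geq2$. The determinant of $\gamma$ is $N_{\Q_2(\zeta)/\Q_2}(\zeta)^m=1$. By \cite{BBGS}, the spectrum $E\wedge S\langle\det\rangle$ is equivariantly the smash product of $E$ with a $2$-complete sphere on which the group acts through the determinant. So it is $G$-equivalent to $E$.

Since $IE\simeq DE\wedge I$, Theorem \ref{thm:dual}, \eqref{eq:SW}, and Remark \ref{rem:modules} show that the homomorphism $\kappa_h\to\Pic(E^{hG})$ sends $\mathsf P$ to $\Sigma^VE$, where
\[
V=m(h+1)\R[G/C_2]+2-\lambda+h-h^2.
\]
Here $e_1(V)=-2(h+2)$, and $e_j(V)=(h-2)(h+1)$ for $j\geq2$. The first term of $\eta_n(V)$ has denominator $2^{h+n-\nu_2(h+2)}$. The other terms vanish if $h=2$. If $h\geq4$, their denominators divide $2^{n+h/2-1}$, which is smaller because $\nu_2(h+2)\leq h/2$. So $\eta_n(V)$ has order $2^{h+n-\nu_2(h+2)}$ in $\Q/\Z$, and the result follows from Theorem \ref{thm:periods}.
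\end{proof}

\end{document}
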